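# Sharp lower estimates of ADM mass and Brown–York mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the ADM mass of an asymptotically flat manifold of dimension $3\le n\le 7$ from below by the $L^1$ and $L^{2n/(n+2)}$ norms of the negative part of its scalar curvature. The constants depend only on $n$ and are optimal, and the case of equality is determined. No smallness, Sobolev, spectral or spin assumption is made. The estimate follows from a symmetrization theorem: any negative mass is also the mass of a rotationally symmetric metric whose negative scalar curvature is, up to an arbitrarily small error, no larger in these norms. We also obtain a sharp comparison with hyperbolic balls, and an estimate of the Brown–York mass with optimal constants.

## §1 Introduction

By the positive mass theorem of Schoen and Yau [SY, S] and Witten [W], an asymptotically flat (AF) manifold with scalar curvature $\mathcal R\ge0$ has ADM mass $\mathfrak m\ge 0$, and the mass vanishes only for Euclidean space. Since $\mathcal R$ represents the energy density, the theorem says nothing once some negative energy is present. Yau asked how far the hypothesis $\mathcal R\geq 0$ can be weakened.

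L. Zhang and X. Zhang [ZZ] replaced it by spectral conditions on the conformal Laplacian. Shi and Tam [ST2] estimated $\mathfrak m$ from below by integrals of the positive and negative parts $\mathcal R_\pm$, assuming that $\|\mathcal R_-\|_{n/2}$ is small compared with the Sobolev constant of the manifold. Extending work of Bray–Finster [BF] and Finster–Kath [FK], they also gave estimates involving the full curvature tensor. The more recent positive mass theorems in [BO, MO] allow negative scalar curvature when it is compensated by an auxiliary function or vector field; see [Mc] for their relation to conformal changes. The lower bound of [BKKS] weights $\mathcal R$ by the gradient of a harmonic function.

Each of these results needs information on the manifold beyond the size of $\mathcal R_-$. We show that no such information is necessary, and we find the optimal bound.

Let $\omega$ be the area of the unit sphere in $\mathbb R^n$, and put
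$$
a=\frac{4(n-1)}{n-2},\qquad b=2(n-1)\omega,\qquad Y=n(n-1)|\mathbb S^n|^{2/n},\qquad p_0=\frac{2n}{n+2}.
$$
Thus $Y$ is the Yamabe constant of the round sphere. For $n=3$ we have $a=8$, $b=16\pi$ and $p_0=6/5$. Let
$$
I(M)=\inf\Big\{\int_M a|\nabla u|^2+\mathcal R_+u^2\ \Big|\ u-1\in C_0^\infty(M)\Big\}.
$$
This number is positive unless $\mathcal R_+\equiv0$. Our first result is the following (Theorems 4.2 and 4.3).

**Theorem 1.1.** *Let $(M^n,g)$ be any AF manifold, $3\le n\le7$. Then*
$$
b\,\mathfrak m\ \ge\ I(M)-\int_M\mathcal R_--\frac1Y\Big(\int_M\mathcal R_-^{\frac{2n}{n+2}}\Big)^{\frac{n+2}n}.\tag{1.1}
$$
*In particular,*
$$
b\,\mathfrak m\ \ge\ -\|\mathcal R_-\|_1-\frac1Y\|\mathcal R_-\|_{p_0}^2 .\tag{1.2}
$$
*Equality holds in (1.2) if and only if $(M,g)$ is isometric to $\mathbb R^n$ with the metric*
$$
\Big(1-\lambda\big(1+|x|^2/\ell^2\big)^{-\frac{n-2}2}\Big)^{\frac4{n-2}}\delta_{ij}\tag{1.3}
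$$
*for some $0\le\lambda<1$ and $\ell>0$.*

The first term on the right of (1.2) is the total amount of negative matter. The second is the largest binding energy that such matter could have on a flat background. If $\mathcal R$ has a pointwise lower bound, the extremal configuration is a hyperbolic ball inside a Schwarzschild exterior of negative mass (Theorem 4.4).

**Theorem 1.2.** *Let $(M^n,g)$ be an AF manifold, $3\le n\le 7$, with $\mathcal R\ge-n(n-1)$. Suppose the volume of $\{\mathcal R<0\}$ is at most that of a ball of radius $\ell$ in $\mathbb H^n$. Then*
$$
\mathfrak m\ge-\tfrac12\sinh^n\ell .
$$
*The bound is optimal for every $\ell$.*

Both theorems come from a symmetrization principle (Theorem 4.1).

**Theorem 1.3.** *Let $(M^n,g)$ be an AF manifold, $3\le n\le7$, with $\mathfrak m<0$, and let $\epsilon>0$. Then there is a rotationally symmetric metric on $\mathbb R^n$ with the same mass, whose scalar curvature $\mathcal R^*$ is bounded, nonpositive, and satisfies*
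$$
\|\mathcal R^*\|_p\le\|\mathcal R_-\|_p+\epsilon\qquad\text{for }p=1\text{ and for all }p_0\le p\le\infty .
$$

Next let $(\Omega^3,g)$ be a compact manifold whose boundary $\Sigma$ is connected and has positive Gauss curvature. Let $H$ be the mean curvature of $\Sigma$, and $H_0$ that of its isometric embedding in $\mathbb R^3$. As in [ST2], the Brown–York mass is normalized to be $\mathfrak m_{\rm BY}(\Omega)=\int_\Sigma(H_0-H)$. Shi and Tam proved that it is nonnegative if $\mathcal R\ge0$ and $H>0$ [ST1]. In [ST2] they bounded it from below when $\sup\mathcal R_-$ is smaller than a constant depending on the Sobolev constant, the volume, and the geometry of a collar of $\Sigma$. We remove this restriction (Theorem 5.1 and Example 3).

**Theorem 1.4.** *If $H>0$, then*
$$
2\,\mathfrak m_{\rm BY}(\Omega)\ \ge\ -\int_\Omega\mathcal R_--\frac1Y\Big(\int_\Omega\mathcal R_-^{6/5}\Big)^{5/3}.
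$$
*Neither coefficient on the right can be decreased.*

For general boundaries, upper bounds of $\int_\Sigma H$ under pointwise lower bounds of $\mathcal R$ and $H$ were recently found in [Bä1, FHH]. By [Bä2, Wa], some hypothesis on $H$ is needed for such bounds. We do not try to weaken the condition $H>0$ here.

The proof of Theorem 1.3 has two ingredients.

The first is Bray's inequality for zero area singularities. Robbins [R] proved it for a single singularity in dimension three. Bray and Jauregui [BJ] derived it for several singularities from the Riemannian Penrose inequality and a conjecture on harmonic conformal factors; see also [J]. We need it for disconnected hypersurfaces, so we include a proof, in which a fixed point argument takes the place of that conjecture.

The second is a family of conformal factors which removes the negative scalar curvature from the outside inward. It is a smoothed Hele-Shaw flow, written as an obstacle problem as in [EJ]. Applying the first ingredient along the flow gives a differential inequality, which is an equality in rotational symmetry. From it we read off the symmetric metric. The idea of symmetrizing by capacity instead of volume goes back to Maz'ya [Mz].

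In §2 we construct horizons in a harmonic conformal class and prove the first ingredient. In §3 we study the flow. Theorems 1.1–1.3 are proved in §4, and the estimate of the Brown–York mass in §5. In §6 we give examples on sharpness and compare our results with [ST2].

## §2 Construction of horizons

Throughout, $3\le n\le7$, and manifolds are smooth, connected and orientable. A complete manifold is called *asymptotically flat* if, outside a compact set, it is the exterior of a ball in $\mathbb R^n$ with
$$
|g_{ij}-\delta_{ij}|+|x||\partial g_{ij}|+|x|^2|\partial^2g_{ij}|=O(|x|^{-\tau}),\qquad \mathcal R\in L^1\cap C^{0,\alpha}_{-2-\tau},
$$
for some $\tau>(n-2)/2$ and $0<\alpha<1$. Here $C^{j,\alpha}_{-\tau}$ are the usual weighted Hölder spaces, and we may take $\tau<n-2$. There is no boundary unless one is mentioned. The mass is defined by
$$
b\,\mathfrak m=\lim_{r\to\infty}\int_{|x|=r}(g_{ij,j}-g_{jj,i})\,dS^i ;
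$$
see [Ba].

We write $u\to c$ if $u-c\in C^{2,\alpha}_{-\tau}$ and $\Delta u\in L^1$. In that case we put $\operatorname{Fl}(u)=\lim_{r\to\infty}\int_{|x|=r}\partial_ru$. If $u\to1$, then where $u>0$ the metric $g_u=u^{4/(n-2)}g$ has scalar curvature $u^{-\frac{n+2}{n-2}}(-a\Delta u+\mathcal Ru)$. Its mass is $-2S(u)$, where
$$
S(u)=\frac{\operatorname{Fl}(u)}{(n-2)\omega}-\frac{\mathfrak m}2 .\tag{2.1}
$$
Note that $a(n-2)\omega=2b$. We use the conjugate exponents
$$
k=\frac{2(n-1)}{n-2},\qquad k'=\frac{2(n-1)}n .
$$

Besides the positive mass theorem, we need two known results. Let $N$ be AF with smooth compact boundary $\Sigma$, possibly disconnected. Mean curvatures are taken with respect to the normal $\nu$ pointing toward infinity.

**(A)** [HI, §1] Among the hypersurfaces which separate $\Sigma$ from infinity and are allowed to touch $\Sigma$, there is an outermost one $\Gamma$ of least area. Its exterior is connected and lies in the exterior of every other minimizer. It is $C^{1,1}$, has nonnegative mean curvature, and is smooth and minimal away from $\Sigma$. Almost everywhere on $\Gamma\cap\Sigma$ its mean curvature equals that of $\Sigma$.

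**(B)** (Riemannian Penrose inequality [Br, BL].) If $\mathcal R\ge0$, $\Sigma$ is minimal, and no enclosing hypersurface has less area, then $\mathfrak m\ge\frac12(|\Sigma|/\omega)^{2/k}$.

For a positive function $u\to 1$ on $N$, let $\Gamma_u$ be the hypersurface given by (A) for the metric $g_u$. Let $A(u)=\int_{\Gamma_u}u^k$ be its area in that metric.

**Lemma 2.1.** *For every $0<\epsilon<1$ there is a positive harmonic function $u\to1$ on $N$, smooth up to $\Sigma$, such that $\Gamma_u\cap\Sigma=\emptyset$ and*
$$
\int_\Sigma u^k\le(1+\epsilon)A(u)+\epsilon .\tag{2.2}
$$
*Moreover, $\int_\Sigma u^k$ is bounded independently of $\epsilon$.*

*Proof.* **Step 1: an a priori estimate.** Fix $K\ge1$ such that the mean curvature of $\Sigma$ satisfies $H<kK$. Suppose $u\to1$ is positive and harmonic, satisfies (2.2), and has $-\partial_\nu u\le D$ on $\Sigma$ for some $D>0$. In this step $C$ and $C_1$ depend only on $(N,g)$ and $K$.

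By the Poisson representation, $u\le1+C|x|^{2-n}\int_\Sigma u$ outside a fixed compact set. Comparing $\Gamma_u$ with a coordinate sphere of radius comparable to $(1+\int_\Sigma u)^{1/(n-2)}$, we get $A(u)\le C(1+\int_\Sigma u)^{k/2}$. With (2.2) and Hölder's inequality this gives $\int_\Sigma u^k\le C$.

Let $v\to0$ be harmonic with $-\partial_\nu v+4Kv=4Ku$ on $\Sigma$. The maximum principle gives $u\le1+\frac D{4K}+v$. Since $n>\dim\Sigma$, elliptic estimates and interpolation give
$$
\sup v\le C\|u\|_{L^n(\Sigma)}\le\tfrac12\sup_\Sigma u+C\int_\Sigma u .
$$
Hence $\sup_\Sigma u\le\frac D{2K}+C_1$. From now on fix $D=2KC_1$. Then every such $u$ satisfies
$$
Ku\le D\quad\text{on }\Sigma.\tag{2.3}
$$

**Step 2: a family of harmonic functions.** For $\Lambda>0$ and a smooth function $0\le\zeta\le1$ on $\Sigma$, solve
$$
\Delta u=0\ \text{ in }N,\qquad -\partial_\nu u+\Lambda(1-\zeta)u=D\ \text{ on }\Sigma,\qquad u\to1 .\tag{2.4}
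$$
The solution lies between the positive solutions for $\zeta\equiv0$ and $\zeta\equiv1$, and the latter does not depend on $\Lambda$. Let $\phi\to1$ be harmonic with $\phi=0$ on $\Sigma$. By Green's formula,
$$
\int_\Sigma\partial_\nu u=\operatorname{Fl}(u)=\operatorname{Fl}(\phi)-\int_\Sigma u|\nabla\phi| .\tag{2.5}
$$
Thus $\Lambda\int_\Sigma(1-\zeta)u\le D|\Sigma|+\operatorname{Fl}(\phi)$. We may therefore fix $\Lambda$ so large that, for every $\zeta$,
$$
\int_\Sigma(1-\zeta)u^k\le\epsilon.\tag{2.6}
$$

For small $\delta>0$ choose a partition of unity $\eta_1,\dots,\eta_L$ on $\Sigma$ with supports of diameter less than $\delta$ and with $\sum|\nabla\eta_i|\le C/\delta$. For $z\in[0,1]^L$ let $\zeta_z=\sum z_i\eta_i$. Let $u_z$ be the corresponding solution of (2.4), let $\Gamma_z=\Gamma_{u_z}$, and let $X_z$ be the open exterior of $\Gamma_z$. Large coordinate spheres are mean convex in all the metrics $g_{u_z}$, so all $\Gamma_z$ lie in a fixed compact set.

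We claim that if $\delta$ is small, then for every $z$
$$
\int_{\{x\in\Sigma\,\mid\,d(x,\Gamma_z)<2\delta\}}u_z^k\le(1+\epsilon)A(u_z).\tag{2.7}
$$
The Neumann data of $u_z$ are bounded independently of $\delta$, so $u_z$ is bounded in $C^{1/2}$. Hence $\|\partial_\nu u_z\|_{C^{1/4}(\Sigma)}\le C\delta^{-1/4}$, and Schauder estimates give $|\nabla u_z|\le C\delta^{-1/4}$. By (A), the mean curvature of $\Gamma_z$ in the metric $g$ is then bounded by $C\delta^{-1/4}$.

Put $r=\sqrt\delta$, and let $V_r$ be the volume of a ball of radius $r$ in $\mathbb R^{n-1}$. Since $r\delta^{-1/4}\to0$ and $\delta/r\to0$, the monotonicity formula [Si, §17] gives
$$
\int_{\Gamma_z\cap B_r(x)}u_z^k\ge(1-o(1))\,V_r\,u_z(x)^k\qquad\text{if }d(x,\Gamma_z)<2\delta .
$$
Also $|\Sigma\cap B_r(y)|\le(1+o(1))V_r$ for every $y$. Both estimates are uniform as $\delta\to0$. Integrating the first one over $x\in\Sigma$ and using Fubini's theorem proves (2.7). Fix such a $\delta$.

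**Step 3: a fixed point.** Let $\mathcal I(z)=\{i\mid d(\operatorname{supp}\eta_i,X_z)<\delta\}$ and
$$
\mathcal T(z)=\Big\{y\in[0,1]^L\ \Big|\ y_i=1\text{ for }i\in\mathcal I(z),\ \ \int_\Sigma\zeta_yu_z^k\le(1+\epsilon)A(u_z)\Big\}.
$$
This set is convex. By (2.7) it contains the indicator vector of $\mathcal I(z)$.

The graph of $\mathcal T$ is closed. Indeed, let $z_j\to z$. Then $u_{z_j}$ converges uniformly to $u_z$, so $A(u_{z_j})$ converges to $A(u_z)$. Along a subsequence, $X_{z_j}$ converges in measure to the exterior of a minimizer for $g_{u_z}$, and this exterior contains $X_z$ by (A). If $i\in\mathcal I(z)$, the $\delta$-neighborhood of $\operatorname{supp}\eta_i$ meets $X_z$ in a set of positive measure. So $i\in\mathcal I(z_j)$ for large $j$ in the subsequence, and both conditions defining $\mathcal T$ pass to the limit.

By Kakutani's theorem there is $z\in\mathcal T(z)$. Put $u=u_z$. Then (2.2) follows from (2.6), so Step 1 applies to $u$.

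At a point of $\Gamma_u\cap\Sigma$ we have $\zeta_z=1$, and hence $\partial_\nu u=-D$. By (2.3), $H+k\,\partial_\nu u/u<0$ there. That is, $\Sigma$ has negative mean curvature in $g_u$ at every contact point. By (A) the contact set has measure zero, so $\Gamma_u$ is minimal and smooth. A minimal hypersurface cannot touch $\Sigma$ from outside at a point of negative mean curvature. Hence the contact set is empty. ∎

The inequality for zero area singularities now follows by the argument of [BJ].

**Theorem 2.1.** *Let $N$ be AF with smooth compact boundary $\Sigma$ and $\mathcal R\ge0$. Let $\phi\to1$ be harmonic with $\phi=0$ on $\Sigma$. Then*
$$
\int_\Sigma|\nabla\phi|^{k'}\ge\omega(n-2)^{k'}S(\phi)_+^{\frac{n-1}n}.
$$

*Proof.* Let $u$ be given by Lemma 2.1. Put $\xi=(\frac1\omega\int_\Sigma u^k)^{1/k}$ and $B=(\frac1\omega\int_\Sigma|\nabla\phi|^{k'})^{1/k'}$. The metric $g_u$ has nonnegative scalar curvature, and (B) applies to the exterior of $\Gamma_u$. By (2.2), (2.5) and Hölder's inequality,
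$$
\tfrac12\xi^2-o(1)\le\mathfrak m(g_u)\le-2S(\phi)+\frac{2B\xi}{n-2}\qquad\text{as }\epsilon\to0 .
$$
Maximizing $\frac{2B\xi}{n-2}-\frac12\xi^2$ over $\xi$, we obtain $S(\phi)\le B^2/(n-2)^2$, which is the assertion. ∎

**Corollary 2.1.** *Let $(M,g)$ be AF, and let $\Phi\to1$ be a smooth function having $0$ as a regular value. Suppose that $-a\Delta\Phi\ge\mathcal R_-\cdot(\Phi+\delta)$ on $\{\Phi\ge0\}$ for some $\delta>0$. Then*
$$
\int_{\{\Phi=0\}}|\nabla\Phi|^{k'}\ge\omega(n-2)^{k'}S(\Phi)_+^{\frac{n-1}n}.
$$

*Proof.* If $\Phi>0$ everywhere, the positive mass theorem for $g_\Phi$ gives $S(\Phi)\le0$.

Otherwise let $N$ be the closure of the unbounded component of $\{\Phi>0\}$, and put $U=(\Phi+\delta)/(1+\delta)$. On $N$ the metric $g_U$ has nonnegative scalar curvature. The function $\bar\phi=\Phi/U$ is superharmonic for $g_U$, since $U\Delta\Phi-\Phi\Delta U=\frac\delta{1+\delta}\Delta\Phi\le0$.

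Let $\phi$ be the function of Theorem 2.1 for $(N,g_U)$. Then $\bar\phi\ge\phi$, so $|\nabla\bar\phi|\ge|\nabla\phi|$ on $\partial N$. Green's formula gives $S(\bar\phi)\le S(\phi)$, both computed in $g_U$. Since $(g_U)_{\bar\phi}=g_\Phi$, we have $S(\bar\phi)=S(\Phi)$. Finally, $\int_{\partial N}|\nabla\bar\phi|^{k'}$ computed in $g_U$ equals $\int_{\partial N}|\nabla\Phi|^{k'}$ computed in $g$. ∎

## §3 Construction of a family of conformal factors

In this section $(M,g)$ is AF, and $\rho$ is a fixed smooth function with
$$
\rho>0,\qquad\rho\ge\mathcal R_-,\qquad\rho\in L^1\cap C^{0,\alpha}_{-2-\tau}.\tag{3.1}
$$
Let $G$ be the Green operator of $-a\Delta$ with decay at infinity.

Fix a smooth concave function $\beta_1$ on $\mathbb R$ such that $\beta_1(0)=0$, $\beta_1=1$ on $[1,\infty)$, and $|\beta_1''|$ is nonincreasing on $[0,1]$. For $0<\varepsilon<\frac12$ let $\beta(w)=\beta_1(w/\varepsilon)$. Then for $w\ge0$,
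$$
0\le\beta'\le C/\varepsilon,\qquad\beta'\le\varepsilon|\beta''|,\qquad(\beta')^2\le C|\beta''| .\tag{3.2}
$$
For $0\le t<1$ we consider the problem
$$
a\Delta w=\rho\,(\beta(w)-w),\qquad w\to t.\tag{3.3}
$$

The following picture motivates (3.3) but is not used in the proofs. When $\varepsilon=0$ this is an obstacle problem, and the set $\{w=0\}$ shrinks as $t$ increases. The derivative $\partial_tw$ vanishes on that set. Outside it, $\partial_tw$ is a conformal factor giving nonnegative scalar curvature, as in Corollary 2.1.

**Lemma 3.1.** *Problem (3.3) has a family of solutions, smooth in $t\in[0,1)$, with $w=0$ at $t=0$. Put*
$$
\psi=\partial_tw,\qquad\chi=\partial_t^2w,\qquad\mu=\rho\beta'(w)\psi,
$$
$$
F_\varepsilon(t)=\int_M\rho\,(\beta(w)-w),\qquad E_\varepsilon=(1-t)F_\varepsilon'+F_\varepsilon,\qquad S_\varepsilon(t)=S(\psi).
$$
*Then the following hold.*

*(i) $\max\{0,t-G\rho\}\le w\le t$, $\ 0<\psi\le\frac1{1-t}$, and $\chi\ge0$.*

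*(ii) $F_\varepsilon'=2bS_\varepsilon+b\,\mathfrak m$ and $F_\varepsilon''=a\operatorname{Fl}(\chi)=-\int_M\rho|\beta''|\psi^3$. Moreover $0\le F_\varepsilon\le\int_M\rho$, and $F_\varepsilon(t)$ tends to $0$ as $t\to0$, uniformly in $\varepsilon$.*

*(iii) $(1-\varepsilon)\int_M\mu\le E_\varepsilon\le\int_M\mu$, and $\int_0^1\mu\,dt\le\rho$ at each point of $M$.*

*Proof.* The linearized operator is $\mathcal L=-a\Delta+\rho(\beta'(w)-1)$. By concavity, $1-\beta(w)\le\beta'(w)(\varepsilon-w)$. So every solution satisfies
$$
\mathcal L(1-w)=\rho\big(\beta'\cdot(1-w)+\beta-1\big)\ge(1-\varepsilon)\rho\beta'\ge0.\tag{3.4}
$$
Thus, as long as $\sup w<1$, the operator $\mathcal L$ obeys the maximum principle. Being Fredholm of index zero, it is then an isomorphism from $C^{2,\alpha}_{-\tau}$ to $C^{0,\alpha}_{-2-\tau}$.

The implicit function theorem continues the solution $w=0$ from $t=0$. Along the branch,
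$$
\mathcal L\psi=0,\quad\psi\to1;\qquad\mathcal L\chi=\rho|\beta''|\psi^2,\quad\chi\to0.\tag{3.5}
$$
Hence $0<\psi\le\frac{1-w}{1-t}$, $\chi\ge0$ and $w\ge0$. Since $0\le\beta(w)-w\le1$ on $[0,1]$, we get $t-G\rho\le w\le t$. With Schauder estimates, these bounds show that the branch exists for all $t<1$. This proves (i).

We have $F_\varepsilon=a\operatorname{Fl}(w)$, $F_\varepsilon'=a\operatorname{Fl}(\psi)$ and $F_\varepsilon''=a\operatorname{Fl}(\chi)$. Green's formula for $\psi$ and $\chi$ gives the expression for $F_\varepsilon''$. For a cutoff function $0\le\eta\le1$ of compact support,
$$
F_\varepsilon(t)\le a\int_Mw\Delta\eta+\int_M(1-\eta)\rho\le C_\eta t+\int_M(1-\eta)\rho .
$$
This proves (ii).

Green's formula for $\psi$ and $1-w$ gives $E_\varepsilon=\int_M\psi\,\mathcal L(1-w)$. Since $\mathcal L(1-w)\le\rho\beta'$, the first part of (iii) follows from (3.4). The second part holds because $\mu=\partial_t(\rho\beta(w))$. ∎

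Fix a compact interval $J\subset(0,1)$. In the rest of this section $t\in J$, $\varepsilon$ is small, and constants do not depend on $t$ or $\varepsilon$. Since $F_\varepsilon$ is concave and bounded, $S_\varepsilon$ and $\int_M\mu$ are bounded on $J$.

By (i), $\beta'(w)=0$ outside a fixed compact domain $K_0$. There $\psi$ is positive and superharmonic, so $\psi\ge\frac12$ outside a fixed larger domain $K_1$. Choose these domains, and a third one $K$, to be smooth with $K_0\Subset K_1\Subset K$. Then $|\nabla\psi|\le C$ on $\partial K$.

Put $\hat\rho=\rho/a$ and $P=-\Delta+\hat\rho\beta'(w)$. Let $h$ solve $Ph=1$ in $K$ with $h=1$ on $\partial K$. By the maximum principle, and by testing the equation with a cutoff function,
$$
0<h\le C,\qquad\int_K\rho\beta'h\le C.\tag{3.6}
$$

The next estimate is in the spirit of the semiconvexity estimates for the obstacle problem [C]. It is essential that its leading constant is sharp.

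**Lemma 3.2.** *For each $0<\delta<1$ there is $C_\delta$ such that, on $K$,*
$$
|\nabla\psi|\le(1+\delta)\sqrt{\chi\,(\hat\rho+C_\delta h)}+C_\delta h .
$$

*Proof.* By (3.3), (3.5) and the Bochner formula, we have on $K$
$$
\begin{aligned}
P\chi&\ge\hat\rho|\beta''|\psi^2,\\
P(\hat\rho\beta)&\ge\hat\rho|\beta''||\nabla w|^2-C\beta'|\nabla w|-C,\\
P(\psi^2)&\le C-2|\nabla\psi|^2,\\
P|\nabla\psi|&\le\hat\rho|\beta''|\psi|\nabla w|+C\beta'\psi+C(1+|\nabla\psi|),
\end{aligned}
$$
the last at points where $\nabla\psi\ne0$. The third line and the maximum principle give $\psi^2\le Ch$.

For a constant $\lambda>0$ put
$$
Q=(1+\delta)\big(\lambda\chi+\lambda^{-1}\hat\rho\beta\big)-2|\nabla\psi|-\psi^2 .
$$
Since $\lambda\psi^2+\lambda^{-1}|\nabla w|^2\ge2\psi|\nabla w|$, where $\nabla\psi\ne0$ we obtain
$$
PQ\ge\delta\hat\rho|\beta''|\big(\lambda\psi^2+\lambda^{-1}|\nabla w|^2\big)-C\beta'\big(\psi+\lambda^{-1}|\nabla w|\big)-C(1+\lambda^{-1}).
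$$
By the last inequality in (3.2) and the positivity of $\hat\rho$ on $K$, it follows that $PQ>-C_\delta(1+\lambda^{-1})$ with $C_\delta$ independent of $\lambda$.

After enlarging $C_\delta$, the function $Q+C_\delta(1+\lambda^{-1})h$ is nonnegative on $\partial K$ and wherever $\nabla\psi=0$. Elsewhere it is a strict supersolution of $P$. So it has no negative minimum. As $\beta\le1$, we conclude that
$$
2|\nabla\psi|\le(1+\delta)\big(\lambda\chi+\lambda^{-1}(\hat\rho+C_\delta h)\big)+C_\delta h .
$$
Now minimize over $\lambda$ at each point. ∎

Fix $A>0$, and call $t\in J$ *good* if
$$
|F_\varepsilon''(t)|+\int_M\rho\chi\le A.\tag{3.7}
$$
For $0<s_0<\frac18$, let $\zeta\ge0$ be a smooth function on $\mathbb R$ with support in $[s_0,2s_0]$ and integral $1$. Define a measure, supported in $K_1$, by
$$
d\sigma=a\,\zeta(\psi)|\nabla\psi|^2\,dV .
$$

**Lemma 3.3.** *If $t$ is good, then $\int_K|\nabla\psi|^4\le C$ and*
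$$
\int d\sigma\le C,\qquad\int h\,d\sigma\le Cs_0,\qquad\int\chi\,d\sigma\le|F_\varepsilon''|+Cs_0 .
$$
*For each fixed smooth function $y\ge0$, we also have $\int y\,d\sigma\le\int_My\mu+C_ys_0$. The constants may depend on $A$ but not on $s_0$.*

*Proof.* Let $X(s)=\int_s^\infty(s'-s)\zeta(s')\,ds'$. For $s\ge0$ we have $X''=\zeta$, $-1\le X'\le0$ and $0\le X\le X-sX'\le2s_0$. The function $X(\psi)$ vanishes outside $K_1$. Since $a\Delta\psi=\mu-\rho\psi$, for smooth $y\ge0$ on $K$ we get
$$
\int y\,d\sigma\le\int_K\Big(aX(\psi)\Delta y+|X'(\psi)|\,y\mu\Big).
$$
This proves the last assertion, and $y=1$ gives the bound on $\int d\sigma$. For $y=h$ we have $a\Delta h\le\rho\beta'h$. The right side is then at most $2s_0\int_K\rho\beta'h$, and (3.6) applies.

Next let $Z\ge0$ be smooth and convex with $Z(0)=0$, so that $sZ'-Z\ge0$. Apply Green's formula to $\chi$ and $Z(\psi)$. Using $a\Delta\chi\le\rho(\beta'-1)\chi$, we find
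$$
a\int_M\chi Z''(\psi)|\nabla\psi|^2\le Z(1)|F_\varepsilon''|+\int_M\rho\chi\,\big(\psi Z'(\psi)-Z(\psi)\big).
$$
If $Z''=\zeta$ and $Z'(0)=0$, then $Z(1)\le1$ and $sZ'-Z\le2s_0$. This gives the estimate of $\int\chi\,d\sigma$. The choice $Z(s)=s^2$ gives $\int_M\chi|\nabla\psi|^2\le C$.

Finally, $|\nabla\psi|^2\le C(1+\chi)$ on $K$ by Lemma 3.2, and $\int_K\chi\le C$ by (3.7). The $L^4$ bound follows. ∎

Corollary 2.1 does not apply directly to the level sets of $\psi$, because $\mu$ need not vanish outside them. The next lemma corrects this.

**Lemma 3.4.** *Fix $s_0$. For every good $t$ and small $\varepsilon$ there is a smooth function $v\to0$ such that $v\le s_0/2$ and*
$$
-a\Delta(\psi+v)\ge\rho\psi\qquad\text{on }\{\psi+v\ge s_0\}.
$$
*Moreover, $\operatorname{Fl}(v)$, $\|v\|_{W^{1,k'+1}(K)}$ and $\sup_{M\setminus K_1}|v|$ tend to $0$ as $\varepsilon\to0$, uniformly in $t$.*

*Proof.* Here constants may depend on $s_0$ and $A$. Let $\mu_0=\mu$ on $\{\psi\ge s_0/2\}$ and $\mu_0=0$ elsewhere. By (3.2), (3.7) and Lemma 3.1(ii),
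$$
0\le\mu_0\le C/\varepsilon,\qquad\int_M\mu_0\le C\varepsilon .\tag{3.8}
$$

Let $\eta=|\log\varepsilon|^{-2}$. Call a ball $B_r(x)$ with $r\le1$ *heavy* if $\int_{B_r(x)}\mu_0\ge\eta r^{n-2}$. By (3.8), a heavy ball has $r^2\ge c\eta\varepsilon$. Vitali's lemma gives finitely many disjoint heavy balls $B_i$, of radii $r_i$, such that the open set $O=\bigcup5B_i$ contains every heavy ball. By (3.8), $\sum r_i^{n-2}\le C\varepsilon/\eta$.

For $x\notin O$, no ball centered at $x$ is heavy. Therefore
$$
G\mu_0(x)\le C\varepsilon+C\int_0^1\min\Big\{\eta,\frac{r^2}\varepsilon\Big\}\frac{dr}r=o(1).
$$
By the maximum principle, $G(\mu_0\mathbf 1_{M\setminus O})=o(1)$ on all of $M$. The function $\mu_0\mathbf 1_{M\setminus O}$ is upper semicontinuous. So it has a smooth majorant $\mu_1$, supported near $K_0$ and within $\varepsilon$ of it in $L^n$. Then $G\mu_1=o(1)$ uniformly as well.

Let $\mu_2=C_2\sum r_i^{-2}\eta_i$, where $0\le\eta_i\le1$ is smooth, supported in $B_i$, and equal to $1$ on $\frac12B_i$. For a fixed large $C_2$ we have $G\mu_2\ge\sup\psi+1$ on $O$. Put $v=G(\mu_1-\mu_2)$. Then $v\le s_0/2$ for small $\varepsilon$.

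A point where $\psi+v\ge s_0$ lies outside $O$ and has $\psi\ge s_0/2$. There $\mu_2=0$ and $\mu_1\ge\mu$, which gives the differential inequality.

For $1\le p<2$, (3.8) shows that $\|\mu_1\|_p$ tends to $0$, and
$$
\|\mu_2\|_p^p\le C\sum r_i^{n-2p}\le C\eta^{-p}\varepsilon^{2-p}=o(1).
$$
Since $n\le7$, we have $k'+1=3-\frac2n<\frac{2n}{n-2}$. So $W^{2,p}(K)\subset W^{1,k'+1}(K)$ for $p<2$ close to $2$. The remaining assertions follow from the $L^p$ estimates, because $\mu_1$ and $\mu_2$ are supported in a small neighborhood of $K_0$. ∎

We now put
$$
\theta=\frac{n-2}{2n},\qquad q=\frac\theta{1-\theta}=\frac{n-2}{n+2}=p_0-1,\qquad c_n=(2b)^{1-\theta}\big(a(n-2)^2\big)^\theta .
$$
Note that $k'=1+2\theta$.

**Theorem 3.1.** *As $\varepsilon\to0$,*
$$
c_n\int_J(S_\varepsilon)_+^{\frac{n-1}n}dt\le\Big(\int_J|S_\varepsilon'|\,dt\Big)^\theta\Big(\int_J\int_M\rho^q\mu\,dV\,dt\Big)^{1-\theta}+o(1).
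$$

*Proof.* Let $t$ be good, and let $v$ be given by Lemma 3.4. For every regular value $s\in[s_0,2s_0]$ of $\psi+v$, the function $\Phi=(\psi+v-s)/(1-s)$ satisfies
$$
-a\Delta\Phi\ge\rho\,(\Phi+s_0/2)\qquad\text{on }\{\Phi\ge0\}.
$$
Also $(1-s)^2S(\Phi)\ge S_\varepsilon-Cs_0-o(1)$. Apply Corollary 2.1, multiply by $a\zeta(s)$, and integrate in $s$. The coarea formula gives
$$
2b(n-2)^{2\theta}(S_\varepsilon-Cs_0)_+^{\frac{n-1}n}\le a\int_K\zeta(\psi+v)|\nabla(\psi+v)|^{k'+1}+o(1).
$$
Since $v$ is $o(1)$ in $W^{1,k'+1}(K)$ and $\nabla\psi$ is bounded in $L^4(K)$, the right side equals $\int|\nabla\psi|^{2\theta}d\sigma+o(1)$.

By Lemma 3.2 and Hölder's inequality,
$$
\int|\nabla\psi|^{2\theta}d\sigma\le(1+\delta)\Big(\int\chi\,d\sigma\Big)^\theta\Big(\int(\hat\rho^q+C_\delta h^q)\,d\sigma\Big)^{1-\theta}+C_\delta\int h^{2\theta}d\sigma .
$$
Now use Lemma 3.3 with $y=\hat\rho^q$. That lemma also gives $\int h^\gamma d\sigma\le Cs_0^\gamma$ for $0<\gamma<1$. Recall that $F_\varepsilon''=2bS_\varepsilon'$. Choosing first $\delta$, then $s_0$, and then $\varepsilon$ small, we conclude that
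$$
c_n(S_\varepsilon)_+^{\frac{n-1}n}\le|S_\varepsilon'|^\theta\Big(\int_M\rho^q\mu\Big)^{1-\theta}+o(1)\tag{3.9}
$$
as $\varepsilon\to0$, uniformly over good $t$.

The left side of (3.7) is the derivative of $-F_\varepsilon'+\int_M\rho\psi$, which is bounded on $J$. So the times which are not good have measure at most $C/A$, with $C$ independent of $A$. Integrate (3.9) over the good times and apply Hölder's inequality. Since $S_\varepsilon$ is bounded on $J$ and $A$ is arbitrary, the theorem follows. ∎

## §4 Sharp lower bounds of ADM mass

By a *radial model* we mean a metric $g^*=U^{4/(n-2)}\delta_{ij}$ on $\mathbb R^n$, where $U$ is radial, has a positive lower bound, tends to $1$ at infinity, and satisfies
$$
a\Delta U=f\ge0,\qquad f\in L^1\cap L^\infty .
$$
Its scalar curvature and mass are
$$
\mathcal R^*=-fU^{-1/q},\qquad b\,\mathfrak m(g^*)=-\int f\,dx .
$$
Norms of $\mathcal R^*$ are taken with respect to $g^*$. Thus
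$$
|\mathcal R^*|\,dV^*=fU\,dx,\qquad\|\mathcal R^*\|_{p_0}=\|f\|_{L^{p_0}(dx)} .\tag{4.1}
$$

**Theorem 4.1.** *Let $(M,g)$ be AF with $\mathfrak m<0$, and let $\epsilon>0$. There is a radial model of mass $\mathfrak m$ such that $\|\mathcal R^*\|_p\le\|\mathcal R_-\|_p+\epsilon$ for $p=1$ and for all $p_0\le p\le\infty$.*

*Proof.* Let $\xi>0$ be smooth, equal to a multiple of $|x|^{-n-1}$ near infinity, with $\|\xi\|_1\le\epsilon$ and $\|\xi\|_\infty\le\epsilon$. The function $\rho=\frac12(\sqrt{\mathcal R^2+\xi^2}-\mathcal R)$ satisfies (3.1) and $\rho\le\mathcal R_-+\xi$. So it suffices to achieve $\|\mathcal R^*\|_p\le\|\rho\|_p$.

**Step 1: passage to the limit.** By Lemma 3.1, along a sequence $\varepsilon\to0$ the functions $F_\varepsilon$ converge on $(0,1)$ to a concave function $F$ with $F(0+)=0$. Then $S_\varepsilon$ converges, outside a countable set, to the nonincreasing function $S=(F'-b\,\mathfrak m)/(2b)$, where $F'$ is the right derivative. Likewise $E_\varepsilon$ converges, with local uniform bounds, to
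$$
E(t)=b\,\mathfrak m+2b\Big((1-t)S(t)+\int_0^tS\Big)\ge0.\tag{4.2}
$$

Let $y_\varepsilon(t)$ be the mean value of $\rho^q$ with respect to $\mu\,dV$, with $y_\varepsilon=0$ if $\mu\equiv0$. We may assume that $y_\varepsilon$ converges weakly-$*$ to a function $y$, with $0\le y\le\sup\rho^q$. For $p_0\le p<\infty$ we have $(p-1)/q\ge1$. So Jensen's inequality and Lemma 3.1(iii) give
$$
\int_0^1E_\varepsilon\,y_\varepsilon^{\frac{p-1}q}dt\le\int_0^1\int_M\rho^{p-1}\mu\le\int_M\rho^p .
$$
By weak lower semicontinuity, and by Fatou's lemma for $p=1$,
$$
\int_0^1E\,y^{\frac{p-1}q}dt\le\int_M\rho^p\qquad(p=1\text{ or }p_0\le p<\infty).\tag{4.3}
$$
Pass to the limit in Theorem 3.1, and then shrink $J$ to a point. For almost every $t$ we get
$$
c_nS_+^{\frac{n-1}n}\le|S'|^\theta(yE)^{1-\theta}.\tag{4.4}
$$

**Step 2: the model.** Let $T=\sup\{t\mid S(t)>0\}$, with $T=0$ if this set is empty. In (4.2) let $t$ decrease to $T$ if $T<1$, and let $t$ increase to $1$ if $T=1$. In either case we find $2\int_0^TS\ge|\mathfrak m|$. Hence there is $t_0\in(0,T]$ with
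$$
2\int_0^{t_0}S=|\mathfrak m| .
$$
On $(0,t_0)$ put $r(t)=S(t)^{1/(n-2)}$. By (4.4), $r'<0$ almost everywhere, so $r$ is strictly decreasing. Define
$$
U(x)=1-\int_0^{t_0}\min\big\{1,\ S(t)|x|^{2-n}\big\}\,dt .
$$
Then $1-t_0\le U\le1$, and $U$ tends to $1$ at infinity. By (4.2), on the sphere $|x|=r(t)$,
$$
U=1-t-\frac1{S(t)}\int_t^{t_0}S=\frac{E(t)}{2bS(t)} .\tag{4.5}
$$

The measure $a\Delta U$ is the integral over $t\in(0,t_0)$ of the uniform measures of mass $2bS(t)$ on the spheres $|x|=r(t)$. Its total mass is $b|\mathfrak m|$. Since $0<|r'|<\infty$ almost everywhere, the change of variables formula shows that it has a density $f$. For almost every $t$,
$$
f=\frac{2bS}{\omega r^{n-1}|r'|}=\frac{a(n-2)}{r|r'|}\qquad\text{on }|x|=r(t),
$$
and $f=0$ almost everywhere off these spheres.

Raised to the power $1/(1-\theta)$, inequality (4.4) says precisely that $2bS\,f^q\le yE$. By (4.5), this is
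$$
f^q\le y(t)\,U\qquad\text{on }|x|=r(t).\tag{4.6}
$$
In particular $f$ is bounded. Since $U\le1-t$ on this sphere, we also get $r|r'|\ge c(1-t)^{-1/q}$. The function $r|r'|$ is integrable near $t_0$ and $1/q>1$, so $t_0<1$. Thus $U$ defines a radial model of mass $\mathfrak m$.

By (4.6), $|\mathcal R^*|\le y(t)^{1/q}$ on $|x|=r(t)$. This settles $p=\infty$. By (4.1) and (4.5), the measure $|\mathcal R^*|\,dV^*$ corresponds to $E\,dt$. The remaining cases now follow from (4.3). ∎

**Theorem 4.2.** *Every AF manifold satisfies (1.1).*

*Proof.* We first prove (1.2). For a radial model, (4.1) gives
$$
-b\,\mathfrak m=\int fU+\int f(1-U)=\|\mathcal R^*\|_1+a\int|\nabla U|^2 .\tag{4.7}
$$
The sharp Sobolev inequality on $\mathbb R^n$ [A, T] states that $a\int|\nabla V|^2\ge Y\|V\|_{2n/(n-2)}^2$. Equality holds exactly for multiples and translates of $(1+|x|^2/\ell^2)^{-(n-2)/2}$. Hence
$$
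a\int|\nabla U|^2=\int f(1-U)\le\|f\|_{p_0}\|1-U\|_{\frac{2n}{n-2}}\le\|f\|_{p_0}\Big(\frac aY\int|\nabla U|^2\Big)^{1/2}.\tag{4.8}
$$
So $a\int|\nabla U|^2\le Y^{-1}\|\mathcal R^*\|_{p_0}^2$, and (1.2) holds for radial models. By Theorem 4.1 it holds whenever $\mathfrak m<0$. It is trivial when $\mathfrak m\ge0$.

Now let $\varphi$ be smooth with compact support and $0\le\varphi\le\mathcal R_+$. Solve $-a\Delta u+\varphi u=0$ with $u\to1$. Then $0<u\le1$, and
$$
b\,\mathfrak m-b\,\mathfrak m(g_u)=\int_M\big(a|\nabla u|^2+\varphi u^2\big)\ge I(M)-\int_M(\mathcal R_+-\varphi).
$$
The negative part of the scalar curvature of $g_u$ has $L^1$ norm $\int_M\mathcal R_-u^2$ and $L^{p_0}$ norm $\|\mathcal R_-u\|_{p_0}$. Apply (1.2) to $g_u$, and let $\varphi$ tend to $\mathcal R_+$ in $L^1$. This gives (1.1). ∎

**Theorem 4.3.** *Equality holds in (1.2) exactly for the metrics (1.3).*

*Proof.* For these metrics $f$ is a multiple of $(1-U)^{1/q}$, and equality holds throughout (4.8).

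Conversely, suppose equality holds in (1.2). By (1.1), $I(M)=0$, so $\mathcal R\le0$. If $\mathcal R\equiv0$, then $\mathfrak m=0$ and $M$ is Euclidean. Otherwise write $\rho=-\mathcal R$ and put
$$
W=Y^{-1}\|\rho\|_{p_0}^{2-p_0}\rho^{\,p_0-1},\qquad\widetilde W=G\big(\rho(1+W)\big)>0 .
$$

Let $\varphi\in C_0^\infty(M)$ be either nonpositive or supported in $\{\rho>0\}$. Put $v=G\varphi$ and $u=1+sv$. For small $s\ge0$ we have $\rho u-s\varphi\ge0$, and (1.2) for $g_u$ reads
$$
b\,\mathfrak m+s\int_M\varphi+\int_Mu(\rho u-s\varphi)+\frac1Y\|\rho u-s\varphi\|_{p_0}^2\ge0 .
$$
The left side vanishes at $s=0$, so its right derivative there is nonnegative:
$$
0\le2\int_M\rho(1+W)v-2\int_MW\varphi=2\int_M(\widetilde W-W)\varphi .
$$
Taking $\varphi\le0$ gives $W\ge\widetilde W>0$, so $\rho>0$ everywhere. Then every $\varphi$ is allowed, and $W=\widetilde W$.

It follows that $-a\Delta W=\rho(1+W)$, and $W\to0$ by elliptic estimates. So $g_{1+W}$ is AF and scalar flat, and
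$$
b\,\mathfrak m(g_{1+W})=b\,\mathfrak m+\int_M\rho(1+W)=b\,\mathfrak m+\|\rho\|_1+Y^{-1}\|\rho\|_{p_0}^2=0 .
$$
By the positive mass theorem, $g_{1+W}$ is Euclidean. Thus $g=U^{4/(n-2)}\delta_{ij}$ with $U=1/(1+W)$.

The computations (4.7) and (4.8) do not use symmetry. They show that $1-U$ gives equality in the Sobolev inequality. Since $0<U<1$, the metric is of the form (1.3). ∎

Let $V(\ell)$ be the volume of a ball of radius $\ell$ in $\mathbb H^n$. The next result contains the inequality of Theorem 1.2.

**Theorem 4.4.** *Let $(M,g)$ be AF with $\mathcal R\ge-n(n-1)$ and $\int_M\mathcal R_-\le n(n-1)V(\ell)$. Then $\mathfrak m\ge-\frac12\sinh^n\ell$.*

*Proof.* Assume $\mathfrak m<0$, and take the model of Theorem 4.1. Since $U$ is nondecreasing, the area radius $\varrho=U^{2/(n-2)}|x|$ is a coordinate. In this coordinate,
$$
g^*=\frac{d\varrho^2}{1+2z\varrho^{2-n}}+\varrho^2g_{\mathbb S^{n-1}},\qquad\mathcal R^*=-2(n-1)\varrho^{1-n}z'(\varrho),\tag{4.9}
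$$
where $z(\varrho)$ is locally Lipschitz and increases from $0$ to $|\mathfrak m|$.

The bound $|\mathcal R^*|\le n(n-1)+\epsilon$ gives $2z\le(1+\epsilon)\varrho^n$. Hence $2z\varrho^{2-n}\le(1+\epsilon)(2z)^{2/n}$, and
$$
n(n-1)V(\ell)+\epsilon\ge\|\mathcal R^*\|_1=b\int_0^\infty\frac{z'\,d\varrho}{\sqrt{1+2z\varrho^{2-n}}}\ge b\int_0^{|\mathfrak m|}\frac{dz}{\sqrt{1+(1+\epsilon)(2z)^{2/n}}} .
$$
Let $\epsilon\to0$ and substitute $2z=\sinh^ns$. The right side becomes $n(n-1)V(\ell')$, where $\sinh^n\ell'=2|\mathfrak m|$. Therefore $\ell'\le\ell$. ∎

## §5 Lower estimates of Brown–York mass

In this section $n=3$. For a compact manifold $(\Omega,g)$ with smooth boundary $\Sigma$, put
$$
I(\Omega)=\inf\Big\{\int_\Omega8|\nabla u|^2+\mathcal R_+u^2\ \Big|\ u=1\text{ on }\Sigma\Big\}\ge0.
$$

**Theorem 5.1.** *Suppose $\Sigma$ is connected, with positive Gauss curvature and positive mean curvature $H$ with respect to the outward normal. Then*
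$$
2\,\mathfrak m_{\rm BY}(\Omega)\ge I(\Omega)-\|\mathcal R_-\|_1-\frac1Y\|\mathcal R_-\|_{6/5}^2 .
$$

*Proof.* Embed $\Sigma$ isometrically in $\mathbb R^3$. By [ST1, Theorem 2.1 and Lemma 4.2], its exterior carries a scalar flat AF metric which induces the given metric on $\Sigma$, gives it mean curvature $H$, and has mass $\mathfrak m$ with $8\pi\mathfrak m\le\mathfrak m_{\rm BY}(\Omega)$. Glue this exterior to $\Omega$.

Since the mean curvatures agree, [Mi, Proposition 3.1] provides $C^2$ metrics $g_\delta$ which converge uniformly to the glued metric. They coincide with it outside the $\delta$-neighborhood of $\Sigma$, and their scalar curvatures are bounded independently of $\delta$. After a further approximation we may take them to be smooth. Apply (1.2) to $g_\delta$ and let $\delta\to0$. This proves the theorem without the term $I(\Omega)$.

To include that term, let $\varphi$ be smooth with $0\le\varphi\le\mathcal R_+$. Solve $-8\Delta u+\varphi u=0$ with $u=1$ on $\Sigma$. Then $0<u\le1$. The metric $u^4g$ induces the same metric on $\Sigma$ and has mean curvature $H+4\partial_\nu u\ge H$. Therefore
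$$
2\,\mathfrak m_{\rm BY}(g)-2\,\mathfrak m_{\rm BY}(u^4g)=\int_\Omega\big(8|\nabla u|^2+\varphi u^2\big)\ge I(\Omega)-\int_\Omega(\mathcal R_+-\varphi).
$$
As in Theorem 4.2, the two norms of the negative part of the scalar curvature do not increase. Apply the first part to $u^4g$, and let $\varphi$ tend to $\mathcal R_+$ in $L^1$. ∎

## §6 Some examples and applications

**Example 1.** Theorem 1.2 is optimal. In (4.9) take $2z=\min\{\varrho^n,\sinh^n\ell\}$. The result is a hyperbolic ball of radius $\ell$ joined to a Schwarzschild exterior of mass $-\frac12\sinh^n\ell$. Now cut off $z'$ smoothly just before $\varrho=\sinh\ell$. This gives smooth AF metrics which satisfy the hypotheses of Theorem 1.2 and have mass arbitrarily close to this value.

**Example 2.** The mass cannot be bounded below in terms of $\|\mathcal R_-\|_1$ alone. For large $\ell$, the metrics of Example 1 have $|\mathfrak m|$ comparable to $e^{n\ell}$ and $\int|\mathcal R|^p$ comparable to $e^{(n-1)\ell}$. Rescale them so that $\mathfrak m=-1$. Then $\|\mathcal R\|_p$ tends to $0$ as $\ell\to\infty$, for every $1\le p<\frac32-\frac1n$. After a further rescaling we see that, for such $p$, no function of $\|\mathcal R_-\|_1$ and $\|\mathcal R_-\|_p$ bounds the mass from below on bounded sets of these norms.

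For $p\ge p_0$ such a bound follows from (1.2) by interpolation. We do not know what happens for $\frac32-\frac1n\le p<p_0$, which is $\frac76\le p<\frac65$ when $n=3$.

**Example 3.** The coefficients in Theorem 1.4 are optimal. On the unit ball $B\subset\mathbb R^3$ let $f\ge0$ be smooth and not identically zero, and solve $-8\Delta V=f$ with $V=0$ on $\partial B$. For small $\lambda>0$, the metric $(1-\lambda V)^4\delta_{ij}$ has round boundary, $H>0$ and $\mathcal R\le0$. Moreover,
$$
-2\,\mathfrak m_{\rm BY}=\lambda\int_Bf=\|\mathcal R\|_1+8\lambda^2\int_B|\nabla V|^2,\qquad\|\mathcal R\|_{6/5}=\lambda\|f\|_{6/5}.
$$
Letting $\lambda\to0$ shows that the coefficient of $\int\mathcal R_-$ cannot be decreased. For $f=(\ell^2+|x|^2)^{-5/2}$, the quotient $8\int_B|\nabla V|^2/\|f\|_{6/5}^2$ tends to $1/Y$ as $\ell\to0$. So the second coefficient cannot be decreased either.

**Applications.** By Hölder's inequality, $\|\mathcal R_-\|_{p_0}^2\le\|\mathcal R_-\|_1\|\mathcal R_-\|_{n/2}$. Theorem 1.1 therefore gives an answer to Yau's question: the ADM mass is nonnegative whenever
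$$
I(M)\ge\Big(1+\frac1Y\|\mathcal R_-\|_{n/2}\Big)\int_M\mathcal R_- .\tag{6.1}
$$

This contains the criterion of [ST2, Theorem 1.1(a)]. To see this, let $n=3$ and let $\Lambda$ be the Sobolev constant of $M$, so that $8\Lambda\le Y$. The criterion requires $\|\mathcal R_-\|_{3/2}<2\Lambda$ and
$$
\big(2\Lambda-\|\mathcal R_-\|_{3/2}\big)\int_M\mathcal R_+\ge\big(2\Lambda+\|\mathcal R_+\|_{3/2}\big)\int_M\mathcal R_- .
$$
For $u-1\in C_0^\infty(M)$, the Sobolev and Hölder inequalities give $\|\mathcal R_+\|_{3/2}\int_M|\nabla u|^2\ge\Lambda\int_M\mathcal R_+(1-u)^2$. Minimizing pointwise in $u$, we get
$$
I(M)\ge\frac{8\Lambda}{8\Lambda+\|\mathcal R_+\|_{3/2}}\int_M\mathcal R_+ .
$$
Hence the criterion implies (6.1).

Our estimates also cover manifolds on which the smallness condition of [ST2] never holds. If $\|\mathcal R_-\|_{3/2}<8\Lambda$, then $g$ is conformal to an AF metric of nonnegative scalar curvature. The manifold $\mathbb R^3\#T^3$ carries no such metric [Wt], while Theorems 1.1–1.3 apply to every AF metric on it.
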